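\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\D{\mathcal{D}}
\def\Z{\mathcal{Z}}
\def\En{\mathcal{E}}
\def\G{\mathsf{G}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Tolerance in Gaussian zeroes: a Poincar\'e inequality and a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Z$ be the zero set of the planar Gaussian analytic function. Ghosh showed that, given the zeroes outside a bounded domain, those inside have a density on their support comparable to a squared Vandermonde. The constants are random and depend on the domain. We prove a global form of this tolerance: every local smooth function $F$ of the zeroes satisfies
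\[ \Var F\le 2\G\;\E\sum_{z\in\Z}|\nabla_zF|^2, \]
where $\G$ is Catalan's constant. Consequently the interacting Brownian motion associated with $\Z$ has a spectral gap. The inequality follows from a covariance bound that holds for every Gaussian analytic function on a Riemann surface, with arbitrary mean. This bound also gives a Poincar\'e constant of the optimal order $1/N$ for the roots of elliptic polynomials of degree $N$. For the hyperbolic ensemble of intensity $L$, the inequality holds uniformly in the mean if and only if $L>1$.
\end{abstract}

\section{Introduction}\label{intro}

Ghosh and Peres \cite{GP} discovered that the zeroes of the planar Gaussian analytic function (GAF) outside a disk determine the number and the sum of the zeroes inside. They also showed that the inside zeroes are otherwise free to move, a property called tolerance. Ghosh \cite{Gh} quantified this freedom, one domain and one outside configuration at a time. Our aim is a quantitative form of tolerance which involves all the zeroes at once and has a numerical constant.

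We begin with some notation. A \textsl{configuration} on a surface $M$ is a locally finite multiset $\Upsilon\subset M$. A real function $F$ of configurations \textsl{depends only on} $B$ if $F(\Upsilon)=F(\Upsilon\cap B)$ for all $\Upsilon$, and it is \textsl{local} if this holds for some compact $B$. It is \textsl{smooth} if $(z_1,\dots,z_n)\mapsto F(\{z_1,\dots,z_n\})$ is $C^\infty$ on $M^n$ for each $n$. Given a metric on $M$, let $\nabla_zF$ be the gradient of $F$ in the position of the point $z\in\Upsilon$. For a point process $\Z$ we put
\[ \En(F)=\E\sum_{z\in\Z}|\nabla_zF(\Z)|^2 . \]
We say that $\Z$ satisfies the \textsl{Poincar\'e inequality with constant $C$} if $\Var F(\Z)\le C\,\En(F)$ for all local smooth $F$ with $F(\Z)\in L^2$.

Throughout, $\xi_0,\xi_1,\dots$ are independent standard complex Gaussians. The planar GAF is $\sum_n\xi_nz^n/\sqrt{n!}$; see \cite{HKPV} for background. Our starting point is the following result.

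\begin{theorem}[\cite{GP}, \cite{Gh}]\label{old}
Let $\Z$ be the zero set of the planar GAF and let $\D$ be a disk. The number $N$ and the sum $S$ of the points of $\Z\cap\D$ are a.s.\ functions of $\Z\setminus\D$. Given $\Z\setminus\D$, these points, in random order, have a density with respect to Lebesgue measure on $\Sigma=\{\zeta\in\D^N:\sum_j\zeta_j=S\}$. This density lies between two positive multiples of $\prod_{i<j}|\zeta_i-\zeta_j|^2$. The multiples depend on $\D$ and on $\Z\setminus\D$.
\end{theorem}

Theorem \ref{old} was extended to other Gaussian ensembles in \cite{GGT}. Bounds of this type are the input to Osada's construction of interacting Brownian motions with a prescribed equilibrium \cite{Os96,Os13}. They say nothing about how fast such a motion relaxes, because their constants are not uniform. That is the role of a Poincar\'e inequality.

For the Ginibre ensemble, the other model treated in \cite{Gh}, this question was settled recently. Chafa\"i \cite{Ch} found the optimal Poincar\'e inequality for the finite ensemble, and Suzuki \cite{Su} computed the spectral gap of the finite and infinite unlabelled dynamics. That model is determinantal and has a pair interaction. The GAF zeroes have neither property. For them, the inequality follows from the work of Nazarov and Sodin \cite{NS11} when $F$ is a linear statistic, and we know of no earlier result for general $F$.

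Let $\G=0.9159\ldots$ be Catalan's constant. In this paper we prove the following theorems.

\begin{theorem}\label{plane}
Let $\Z$ be the zero set of the planar GAF, with the Euclidean metric on $\C$.

\noindent(i) $\Z$ satisfies the Poincar\'e inequality with constant $2\G$. The best constant is at least $1/16$.

\noindent(ii) Let $F_1,F_2\in L^2$ be smooth functions of finite energy which depend only on two compact sets at distance $d$. Then, whatever the size of these sets,
\[ |\Cov(F_1,F_2)|\le 2\G\,e^{-d^2/2}\sqrt{\En(F_1)\En(F_2)} . \]
(iii) For every entire function $h$, both upper bounds hold for the zeroes of $h+\sum_n\xi_nz^n/\sqrt{n!}$, with $\pi^2/2$ in place of $2\G$.
\end{theorem}

The interacting Brownian motion for $\Z$ is the diffusion whose Dirichlet form is the closure of $\frac12\En$, taken on the local smooth functions in $L^2$ of finite energy.

\begin{theorem}\label{gap}
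For the planar GAF zeroes this form is closable, and its closure defines a reversible diffusion of configurations. The semigroup $P_t$ of this diffusion satisfies
\[ \|P_tF-\E F\|_{L^2}\le e^{-t/(4\G)}\,\|F-\E F\|_{L^2}\qquad\text{for all }F\in L^2,\ t\ge0 . \]
Its spectral gap lies between $1/(4\G)$ and $8$.
\end{theorem}

The next result concerns finite ensembles. The elliptic polynomial of degree $N$ is $p_N(z)=\sum_{n=0}^N\binom Nn^{1/2}\xi_nz^n$. We regard its roots as points of the round unit sphere.

\begin{theorem}\label{sphere}
(i) The roots of $p_N$ satisfy the Poincar\'e inequality with constant $8\G/N$. The best constant is at least $1/(4N+2)$. For every polynomial $h$ of degree at most $N$, the roots of $h+p_N$ satisfy the inequality with constant $2\pi^2/N$.

\noindent(ii) Let $M$ be a compact Riemann surface with a Hermitian holomorphic line bundle of positive curvature, and give $M$ the metric defined by the curvature form. Let $(e_n)$ be an orthonormal basis of the holomorphic sections of the $N$-th power of the bundle, and let $h$ be any such section. For all large $N$, the zeroes of $h+\sum_n\xi_ne_n$ satisfy the Poincar\'e inequality with constant $C/N$, where $C$ does not depend on $N$ or $h$.
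\end{theorem}

Finally, for $L>0$ let $f_L$ be the centred GAF on the unit disk with covariance $(1-z\bar w)^{-L}$. We use the hyperbolic metric $|dz|/(1-|z|^2)$.

\begin{theorem}\label{hyp}
The zeroes of $h+f_L$ satisfy a Poincar\'e inequality with a constant independent of the holomorphic function $h$ if and only if $L>1$. For $L\le 1/2$ the zeroes of $f_L$ itself satisfy no Poincar\'e inequality.
\end{theorem}

Thus, although the number and the sum of the planar zeroes are rigid in every domain, no observable relaxes slowly. All the upper bounds come from one covariance inequality, Theorem \ref{abs}, which makes no assumption on the covariance kernel or on the mean. We do not determine the best constants, and we leave open the centred hyperbolic case with $1/2<L\le1$.

\section{The General Setup}\label{setup}

Let $M$ be a connected Riemann surface with a conformal metric $\lambda(z)|dz|^2$ and area measure $dA$. Let $e_0,e_1,\dots$ be finitely or infinitely many non-zero holomorphic sections of a line bundle on $M$. Except in Theorem \ref{sphere}, they are simply holomorphic functions. We assume that, in local trivializations,
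\[ K(z,w)=\sum_ne_n(z)\overline{e_n(w)} \]
converges locally uniformly and that $K(z,z)>0$ everywhere. Fix a holomorphic section $h$, and set
\[ f=h+\sum_n\xi_ne_n,\qquad \Z=\Z(f)=\text{the zero set of }f . \]
For a section $s$ we use the normalized quantities
\[ \|s(z)\|=\frac{|s(z)|}{\sqrt{K(z,z)}},\qquad \|s'(z)\|=\frac{|s'(z)|}{\sqrt{\lambda(z)K(z,z)}}, \]
the second only at zeroes of $s$. The modulus of the correlation between $f(z)$ and $f(w)$ is
\[ \kappa(z,w)=\frac{|K(z,w)|}{\sqrt{K(z,z)K(w,w)}} . \]
None of these depends on the coordinate or the trivialization.

Fix $n$ and write $f=f_*+\xi_ne_n$. At each fixed point $f$ is a.s.\ non-zero, so a.s.\ $f_*$ and $e_n$ have no common zero. The zeroes of $f$ are then the solutions of
\begin{equation}\label{q}
q(z)=\xi_n,\qquad\text{where } q=-f_*/e_n ,
\end{equation}
and $q'=-f'/e_n$ at each solution. Hence the zeroes in a given compact set are simple for all but finitely many values of $\xi_n$. In particular, all zeroes are a.s.\ simple.

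We need the following standard form of the Kac--Rice formula.

\begin{proposition}\label{KR}
For every measurable $\Psi\ge0$,
\[ \E\sum_{w\in\Z(f)}\frac{\Psi(w,f)}{\|f'(w)\|^2}\le\frac1\pi\int_Me^{-\|h(w)\|^2}\,\E\big[\Psi(w,f)\,\big|\,f(w)=0\big]\,dA(w). \]
\end{proposition}

\begin{proof}
By partitioning $M$, we may assume that $\Psi$ is supported in a chart on which some $e_n$ does not vanish. Condition on $f_*$ and change variables from $\xi_n$ to $w$ using (\ref{q}). The Jacobian is $|f'(w)/e_n(w)|^2$, so
\[ \E\sum_{w\in\Z(f)}\frac{\Psi(w,f)}{|f'(w)|^2}\le\int\E\bigg[\Psi\big(w,f_*+q(w)e_n\big)\frac{e^{-|q(w)|^2}}{\pi|e_n(w)|^2}\bigg]d^2w . \]
The integrand is $\E[\Psi(w,f)\mid f(w)=0]$ times the density of $f(w)$ at $0$. That density equals $e^{-\|h(w)\|^2}/(\pi K(w,w))$. Now replace $\Psi$ by $\lambda(w)K(w,w)\Psi$.
\end{proof}

Taking $\Psi=1_B(w)\|f'(w)\|^2$ shows that the intensity measure of $\Z$ is locally finite and absolutely continuous. Call a local smooth $F$ a \textsl{test function} if $F$ and $\sum_z|\nabla_zF|^2$ are bounded. A test function has an \textsl{energy density} $\eps_F\in L^1(dA)$, defined by
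\begin{equation}\label{density}
\int_B\eps_F\,dA=\E\sum_{z\in\Z\cap B}|\nabla_zF|^2\qquad\text{for Borel }B\subset M .
\end{equation}

\section{Covariances of functions of zeroes: abstract setting}\label{abstractsec}

For $0\le\kappa\le1$ define
\begin{equation}\label{J}
J(\kappa)=\int_0^{\pi/2}\frac{d\theta}{\sqrt{1-\kappa^2\sin^2\theta}}\quad\text{if }h=0,\qquad\quad J(\kappa)=\frac{\pi}{\sqrt{1-\kappa^2}}\quad\text{if }h\ne0 .
\end{equation}
Both functions are increasing, and the first is smaller than the second. Since $\int_0^{\pi/2}(\theta/\sin\theta)\,d\theta=2\G$, we have
\begin{equation}\label{intJ}
\int_0^1J(\kappa)\,d\kappa=2\G\quad\text{if }h=0,\qquad\quad\int_0^1J(\kappa)\,d\kappa=\frac{\pi^2}2\quad\text{if }h\neq0 .
\end{equation}

\begin{theorem}\label{abs}
In the setup of Section \ref{setup}, put
\[ \Gamma(z,w)=\frac1{2\pi}\,\kappa(z,w)\,J\big(\kappa(z,w)\big). \]
Then any two test functions satisfy
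\[ |\Cov(F_1,F_2)|\le\iint_{M\times M}\Gamma(z,w)\sqrt{\eps_{F_1}(z)\,\eps_{F_2}(w)}\;dA(z)\,dA(w). \]
\end{theorem}

The proof is given in Sections \ref{estimates} and \ref{proofabs}. The statement has the form of the covariance estimates of Helffer and Sj\"ostrand \cite{HS} and Menz \cite{Me} for spin systems. No convexity is assumed here.

We explain the main point. The Poincar\'e inequality for the coefficients $\xi_n$ does not suffice, because a zero $z$ responds to a change of the coefficients with speed $1/\|f'(z)\|$. This weight is unbounded, and $F$ may concentrate its gradient where the weight is large.

We use instead the classical interpolation formula for Gaussian covariances (see \cite{HPS}). It gives a sum over a zero $z$ of $f$ and a zero $w$ of a correlated copy $f_\tau$. Cauchy--Schwarz lets us pair the gradient at $z$ with the weight $\|f_\tau'(w)\|^{-2}$ of the \textsl{other} zero, and Proposition \ref{KR} cancels that weight exactly. The remaining integral over $\tau$ is still unbounded, of order $\log(1/\|f(w)\|)$. We remove this logarithm by inserting the ratio $\|f(w)\|/\|f_\tau(z)\|$ as a Schur weight. This last step was suggested by the bounds on off-diagonal terms in the theory of planar point interactions \cite{DFT}, where traces on subspaces of real codimension two also appear.

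\section{Reduction to test functions}\label{reduction}

Let $F\in L^2$ be smooth, with $\En(F)<\infty$, and let it depend only on a compact set $B$. Let $U$ be any neighbourhood of $B$. We claim that there are test functions $F_k$, depending only on $U$, such that $F_k\to F$ in $L^2$ and $\En(F_k-F)\to0$.

By composing $F$ with smooth truncations, we may assume that it is bounded. Take $\varphi\in C_c^\infty(U)$ with $\varphi\ge0$, $\varphi=1$ on $B$ and $|\nabla\varphi|^2\le C\varphi$. Take $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and put
\[ F_k=F\cdot\chi\Big(\frac1k\sum_z\varphi(z)\Big). \]
The cutoff bounds the number of points in $B$, and its own squared gradient is $O(1/k)$ uniformly. So $F_k$ is a test function, and the claim follows by dominated convergence.

Combining this with Theorem \ref{abs} and $\int\eps_F\,dA=\En(F)$, we obtain:

\begin{corollary}\label{norm}
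If the integral operator with kernel $\Gamma$ has norm at most $C$ on $L^2(M,dA)$, then $\Z$ satisfies the Poincar\'e inequality with constant $C$. By Schur's test, this is the case if some positive function $p$ satisfies $\int\Gamma(z,w)p(w)\,dA(w)\le Cp(z)$ for all $z$.
\end{corollary}

\section{The planar GAF zeroes}\label{planesec}

We first record a lower bound, which will be used for all three invariant ensembles.

\begin{proposition}\label{lower}
Let $f$ be the planar GAF, $p_N$ or $f_L$. Let $\rho$ be the intensity of its zeroes with respect to $dA$, and put $u(z)=\kappa(0,z)^2$. If $\Z$ satisfies the Poincar\'e inequality with constant $C$, then
\[ C\ge\frac1{16\pi^2\rho}\int_M|\nabla u|^2\,dA . \]
\end{proposition}

\begin{proof}
For $\varphi\in C_c^\infty(M)$ let $F=\sum_{z\in\Z}\varphi(z)$. Up to an additive constant, $F=\frac1{2\pi}\int\log\|f\|\,\Delta\varphi\,dA$. The variable $Y=\|f(0)\|^2$ has variance $1$. Also $\E[Y\mid f(z)]=u(z)\|f(z)\|^2+1-u(z)$, which gives $\Cov(\log\|f(z)\|,Y)=u(z)/2$. Hence
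\[ \Big(\frac1{4\pi}\int\nabla\varphi\cdot\nabla u\,dA\Big)^2=\Cov(F,Y)^2\le\Var F\le C\rho\int|\nabla\varphi|^2\,dA . \]
Let $\varphi$ approximate the compactly supported function $(u-\delta)_+$, and then let $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
Here $\kappa(z,w)=e^{-|z-w|^2/2}$. With $r=|z-w|$ we have $d\kappa=-\kappa r\,dr$. Since $J$ is increasing, for every $d\ge0$ we get
\begin{equation}\label{tail}
\int_{|w-z|\ge d}\Gamma(z,w)\,dA(w)=\int_0^{e^{-d^2/2}}J(\kappa)\,d\kappa\le e^{-d^2/2}\int_0^1J(\kappa)\,d\kappa .
\end{equation}
Take $d=0$. Corollary \ref{norm} with $p=1$, together with (\ref{intJ}), gives the Poincar\'e inequalities in (i) and (iii).

If test functions $F_1,F_2$ depend only on compact sets at distance $d$, then $\eps_{F_1}$ and $\eps_{F_2}$ vanish off these sets. We may therefore restrict $\Gamma$ to $|z-w|\ge d$ in Theorem \ref{abs}. Schur's test and (\ref{tail}) give the covariance bounds in (ii) and (iii). The general case follows from Section \ref{reduction} by shrinking the neighbourhoods $U$.

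Finally, $\rho=1/\pi$ and $u=e^{-|z|^2}$, so $\int|\nabla u|^2dA=\pi$. Proposition \ref{lower} gives the lower bound $1/16$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
We deduce closability from Theorem \ref{old}. Suppose that $F_k\to0$ in $L^2$ and that $\E\sum_z|\nabla_zF_k-V_z|^2\to0$, where $\E\sum_z|V_z|^2<\infty$. We must show that $V=0$.

Fix a disk $\D$ and condition on $\Z\setminus\D$. Let $\Sigma^\circ$ be the part of $\Sigma$ on which the coordinates are distinct. Pass to a subsequence. By the lower bound in Theorem \ref{old}, for almost every outside configuration we have $F_k\to0$ and $\nabla_{\zeta_j}F_k\to V_{\zeta_j}$ in $L^2_{\mathrm{loc}}(\Sigma^\circ)$. Moving $\zeta_i$ and $\zeta_j$ by opposite vectors is a motion within $\Sigma$. Thus $\nabla_{\zeta_i}F_k-\nabla_{\zeta_j}F_k\to0$ in the sense of distributions on $\Sigma^\circ$, and so $V_{\zeta_i}=V_{\zeta_j}$ a.s. Letting $\D$ increase to $\C$ shows that $V_z$ does not depend on $z\in\Z$. Since $\Z$ is infinite and $\sum_z|V_z|^2<\infty$, we get $V=0$.

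The correlation functions of $\Z$ are locally bounded \cite{NS12}. For a point process with this property whose form is closable, the closure is a quasi-regular Dirichlet form and has an associated reversible diffusion (\cite{Os96}, in the formulation of \cite[Lemma 2.1]{Os10}).

The inequality $\Var F\le4\G\cdot\frac12\En(F)$ from Theorem \ref{plane} passes to the closure. The decay of $P_t$ follows from the spectral theorem. Since the best Poincar\'e constant is at least $1/16$, the gap is at most $8$.
\end{proof}

\section{Other ensembles}\label{othersec}

\subsection{Compact surfaces}

\begin{proof}[Proof of Theorem \ref{sphere}]
(i) For two points at spherical distance $\theta$ we have $\kappa=\cos^N(\theta/2)$. Thus $\sin\theta\,d\theta=-\frac4N\kappa^{2/N-1}d\kappa$, and
\[ \int\Gamma(z,w)\,dA(w)=\int_0^\pi\kappa J(\kappa)\sin\theta\,d\theta=\frac4N\int_0^1\kappa^{2/N}J(\kappa)\,d\kappa\le\frac4N\int_0^1J(\kappa)\,d\kappa . \]
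Corollary \ref{norm} and (\ref{intJ}) give both upper bounds.

For the lower bound put $x=\cos^2(\theta/2)$, so that $u=x^N$ and $|\nabla x|^2=x(1-x)$. The image of $dA$ under $x$ is $4\pi\,dx$ on $[0,1]$. Hence $\int|\nabla u|^2dA=2\pi N/(2N+1)$. Now apply Proposition \ref{lower} with $\rho=N/(4\pi)$.

(ii) We use the estimates of Shiffman and Zelditch for the normalized Szeg\H{o} kernel \cite[Section 2]{SZ}. They imply that there are $b,c,C>0$ such that, for large $N$ and $d=\mathrm{dist}(z,w)$,
\[ \kappa(z,w)\le e^{-cNd^2}\ \text{ if }d\le b\sqrt{\tfrac{\log N}N},\qquad\quad\kappa(z,w)\le C/N\ \text{ otherwise}. \]
The function $x\mapsto e^{-c|x|^2}(1-e^{-2c|x|^2})^{-1/2}$ is integrable on the plane. Therefore $\sup_z\int\Gamma(z,w)\,dA(w)=O(1/N)$, and Corollary \ref{norm} applies.
\end{proof}

One consequence is concentration for non-linear statistics of the roots.

\begin{corollary}
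Let $\mu_N$ be the empirical probability measure of the roots of $h+p_N$, where $\deg h\le N$. Let $W$ be the quadratic Wasserstein distance from $\mu_N$ to any fixed probability measure on the sphere. Then
\[ \P\big(|W-\E W|\ge t\big)\le6\exp\big(-Nt/(\pi\sqrt2)\big)\qquad\text{for all }t>0 . \]
\end{corollary}

\begin{proof}
The function $\sqrt N\,W$ is symmetric and $1$-Lipschitz on the $N$-fold product of spheres. The heat flow approximates it uniformly by smooth functions with the same two properties. A Poincar\'e inequality with constant $C$ implies $\E e^{\pm(F-\E F)/\sqrt C}\le3$ for every such function $F$ \cite[Proposition 4.1]{BL}. Take $C=2\pi^2/N$ and use Markov's inequality.
\end{proof}

\subsection{The hyperbolic plane}

\begin{proof}[Proof of Theorem \ref{hyp}]
Here $\lambda=(1-|z|^2)^{-2}$, $\rho=L/\pi$ and
\[ \kappa(z,w)=\frac{(1-|z|^2)^{L/2}(1-|w|^2)^{L/2}}{|1-z\bar w|^L}. \]

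\textbf{The case $L>1$.} We apply Corollary \ref{norm} with $p(z)=(1-|z|^2)^{1/2}$. The set $\{w:\kappa(z,w)\ge1/2\}$ is a hyperbolic ball of fixed radius about $z$. On it, $p(w)$ is comparable to $p(z)$ and $\Gamma\le C_L/\mathrm{dist}(z,w)$, which is integrable. Off this ball, $\Gamma\le\kappa$.

The Forelli--Rudin estimate \cite[Theorem 1.7]{HKZ} states that, for $t>-1$ and $c>0$,
\[ \int_{|w|<1}\frac{(1-|w|^2)^t}{|1-z\bar w|^{2+t+c}}\,d^2w\le C(1-|z|^2)^{-c}. \]
With $t=(L-3)/2$ and $c=(L-1)/2$ it gives $\int\kappa(z,w)p(w)\,dA(w)\le C_L\,p(z)$, as required.

\textbf{The case $L\le1$.} Suppose that one constant $C$ works for all $h$. Let $g$ be an independent copy of $f_L$, and use the inequality conditionally on $g$, with $h=g$. For real $\chi\in C_c^\infty$, apply it to the real and imaginary parts of
\[ F=\sum_{z\in\Z(g+f_L)}\chi(z)g(z). \]
The standard Gaussian $f_L(0)$ is independent of $g$, so
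\begin{equation}\label{conv}
\big|\E\big[F\,\overline{f_L(0)}\big]\big|^2\le\E\Var(F\mid g)\le C\,\E\sum_{z\in\Z(g+f_L)}|\nabla(\chi g)(z)|^2 .
\end{equation}
The functions $a=(g+f_L)/\sqrt2$ and $b=(g-f_L)/\sqrt2$ are independent copies of $f_L$. At a zero of $a$ we have $g=b/\sqrt2$ and $g'=(a'+b')/\sqrt2$. Since $f_L(0)=(a(0)-b(0))/\sqrt2$ and $\E\,b(z)\overline{b(0)}=1$, we obtain
\[ \E\big[F\,\overline{f_L(0)}\big]=-\frac12\,\E\sum_{z\in\Z(a)}\chi(z)=-\frac L{2\pi}\int\chi\,dA . \]
To bound the right side of (\ref{conv}), note that $\E|b(z)|^2=K(z,z)$ and $\E|b'(z)|^2/\lambda(z)\le L(1+L)K(z,z)$. The term containing $a'$ is bounded by Proposition \ref{KR}, because $\E[\|a'(z)\|^4\mid a(z)=0]=2L^2$. Thus
\[ \Big(\int\chi\,dA\Big)^2\le C'\int\big(\chi^2+|\nabla\chi|^2\big)K(z,z)\,dA . \]

Take $\chi=\psi_R(z)/K(z,z)$. Here $0\le\psi_R\le1$ equals $1$ on the centred hyperbolic ball of radius $R$, vanishes off the ball of radius $R+1$, and has gradient at most $2$. Let $I_R$ be the integral of $1/K(z,z)$ over the ball of radius $R$, so that
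\[ I_R=2\pi\int_0^R\sinh r\,(\cosh r)^{1-2L}\,dr . \]
Since $|\nabla\log K(z,z)|\le2L$, we get $I_R^2\le C''I_{R+1}$. Moreover $I_{R+1}\le C_LI_R$ for $R\ge1$. So $I_R$ is bounded, which is false for $L\le1$.

\textbf{The case $L\le1/2$ and $h=0$.} The function $u=(1-|z|^2)^L$ has infinite Dirichlet integral. Proposition \ref{lower} therefore excludes every finite constant.
\end{proof}

\section{Estimates for the interpolated zeroes}\label{estimates}

We return to the general setup. Let $(\tilde\xi_n)$ be an independent copy of $(\xi_n)$, and let $g=\sum_n\tilde\xi_ne_n$. For $0\le\tau<1$ put $\sigma=\sqrt{1-\tau^2}$ and
\[ f_\tau=h+\sum_n(\tau\xi_n+\sigma\tilde\xi_n)e_n=\tau f+(1-\tau)h+\sigma g . \]
The pair $(f,f_\tau)$ is exchangeable. Given $f$, the value of $f_\tau$ at each point is a non-degenerate Gaussian. So for each $\tau$ the two sections a.s.\ have no common zero.

The next proposition is the key estimate. Its right side does not depend on $f$, however degenerate $f$ may be near $z$.

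\begin{proposition}\label{key}
Condition on $f$, and let $z$ be a zero of $f$. For every measurable $\varphi\ge0$ on $M$,
\[ \int_0^1\E\bigg[\sum_{w\in\Z(f_\tau)}\frac{\varphi(w)}{\|f_\tau'(w)\|^2}\,\frac{\|f(w)\|}{\|f_\tau(z)\|}\;\bigg|\;f\bigg]d\tau\le\frac1\pi\int_M\varphi(w)\,J\big(\kappa(z,w)\big)\,dA(w). \]
\end{proposition}

\begin{proof}
Given $f$, the section $f_\tau/\sigma$ is of the type considered in Section \ref{setup}, with mean $(\tau f+(1-\tau)h)/\sigma$. By Proposition \ref{KR} and Tonelli's theorem, the left side is at most $\frac1\pi\int\varphi(w)I(w)\,dA(w)$, where
\[ I(w)=\int_0^1\frac{|a|}{\sigma^2}\exp\Big(-\frac{|\tau a+(1-\tau)b|^2}{\sigma^2}\Big)\,\E\Big[\frac1{\|f_\tau(z)\|}\;\Big|\;f,\ f_\tau(w)=0\Big]\,d\tau . \]
Here $a=f(w)/\sqrt{K(w,w)}$ and $b=h(w)/\sqrt{K(w,w)}$ in some trivialization. We show that $I(w)\le J(\kappa)$, where $\kappa=\kappa(z,w)$. We may assume $a\ne0$ and $\kappa<1$, and we put $s=\sqrt{1-\kappa^2}$.

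Under the conditioning, $f_\tau(z)/\sqrt{K(z,z)}$ is a complex Gaussian of variance $\sigma^2s^2$. Let $\xi$ be a standard complex Gaussian. From $|x|^{-1}=\frac2{\sqrt\pi}\int_0^\infty e^{-v^2|x|^2}dv$ we get, for $c\in\C$,
\begin{equation}\label{inv}
\E\frac1{|c+s\xi|}=\frac2{\sqrt\pi}\int_0^\infty\exp\Big(-\frac{v^2|c|^2}{1+s^2v^2}\Big)\frac{dv}{1+s^2v^2}\le\frac{\sqrt\pi}s .
\end{equation}
We will use the substitution
\begin{equation}\label{sub}
y=\frac{\tau|a|}\sigma,\qquad dy=\frac{|a|}{\sigma^3}\,d\tau ,
\end{equation}
which maps $[0,1)$ onto $[0,\infty)$.

\textbf{The case $h=0$.} Since $f(z)=0$, we have $f_\tau(z)=\sigma g(z)$. The condition $f_\tau(w)=0$ says that $g(w)/\sqrt{K(w,w)}=-\tau a/\sigma$. Hence $\|f_\tau(z)\|$ has the conditional law of $\sigma|\kappa y+s\xi|$. By (\ref{sub}) and (\ref{inv}),
\begin{align*}
I(w)&=\int_0^\infty e^{-y^2}\,\E\frac1{|\kappa y+s\xi|}\,dy\\
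&=\frac2{\sqrt\pi}\int_0^\infty\!\!\int_0^\infty\exp\Big(-y^2\frac{1+v^2}{1+s^2v^2}\Big)\,dy\,\frac{dv}{1+s^2v^2}
=\int_0^\infty\frac{dv}{\sqrt{(1+v^2)(1+s^2v^2)}} .
\end{align*}
Setting $v=\tan\theta$ gives $I(w)=J(\kappa)$.

\textbf{General $h$.} Let $\beta=\mathrm{Re}(b\bar a/|a|)$ and $x(\tau)=(\tau|a|+(1-\tau)\beta)/\sigma$. Then $|\tau a+(1-\tau)b|\ge\sigma|x(\tau)|$, so the inequality in (\ref{inv}) gives
\[ I(w)\le\frac{\sqrt\pi}s\int_0^1\frac{|a|}{\sigma^3}\,e^{-x(\tau)^2}\,d\tau . \]
If $\beta\ge0$, then $x\ge y\ge0$, and by (\ref{sub}) the integral is at most $\sqrt\pi/2$. If $\beta<0$, then
\[ x'(\tau)=\frac{|a|-(1-\tau)\beta}{\sigma^3}\ge\frac{|a|}{\sigma^3}, \]
and the integral is at most $\int_{\mathbb R}e^{-x^2}dx=\sqrt\pi$. In both cases $I(w)\le\pi/s$.
\end{proof}

\section{Proof of Theorem \ref{abs}}\label{proofabs}

\textbf{Step 1: differentiation in the coefficients.} Let $F$ be a test function depending only on the compact set $B$, and regard $F(\Z(f))$ as a function of $(\xi_n)$. Fix $n$. By the remarks around (\ref{q}), for almost all values of the other coefficients it is a bounded function of $\xi_n$ which is smooth off a finite set. A simple zero $z$ is holomorphic in $\xi_n$, with derivative $-e_n(z)/f'(z)$. In terms of Wirtinger derivatives,
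\begin{equation}\label{chain}
\frac{\partial F}{\partial\xi_n}=-\sum_{z\in\Z(f)}\frac{\partial F}{\partial z}\,\frac{e_n(z)}{f'(z)},\qquad\text{where }\ \Big|\frac{\partial F}{\partial z}\Big|=\frac{\sqrt{\lambda(z)}}2\,|\nabla_zF| .
\end{equation}
By the triangle inequality in $\ell^2$, Cauchy--Schwarz and Proposition \ref{KR},
\[ \E\sum_n\Big|\frac{\partial F}{\partial\xi_n}\Big|^2\le\frac14\Big(\sup\sum_z|\nabla_zF|^2\Big)\,\E\sum_{z\in\Z(f)\cap B}\frac1{\|f'(z)\|^2}<\infty . \]
Finite subsets of the plane are removable for Sobolev functions. So (\ref{chain}) gives the weak derivatives of $F$, and $F$ lies in the Gaussian Sobolev space $W^{1,2}$.

\textbf{Step 2: interpolation.} For real $F_1,F_2\in W^{1,2}$, expansion in Hermite polynomials gives the classical identity
\[ \Cov(F_1,F_2)=2\,\mathrm{Re}\int_0^1\E\sum_n\frac{\partial F_1}{\partial\xi_n}(\xi)\;\overline{\frac{\partial F_2}{\partial\xi_n}(\tau\xi+\sigma\tilde\xi)}\;d\tau . \]
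Insert (\ref{chain}). The sum over $n$ produces $K(z,w)$, and therefore
\begin{equation}\label{double}
|\Cov(F_1,F_2)|\le\frac12\int_0^1\E\sum_{z\in\Z(f)}\ \sum_{w\in\Z(f_\tau)}\kappa(z,w)\,\frac{|\nabla_zF_1|\,|\nabla_wF_2|}{\|f'(z)\|\,\|f_\tau'(w)\|}\;d\tau .
\end{equation}
Here $F_1$ is evaluated at $\Z(f)$ and $F_2$ at $\Z(f_\tau)$.

\textbf{Step 3: the Schur test.} Choose finite-valued versions $\eps_1,\eps_2$ of the energy densities of $F_1,F_2$. By (\ref{density}), the terms of (\ref{double}) with $\eps_1(z)=0$ or $\eps_2(w)=0$ vanish a.s., and we discard them. For the remaining terms put
\[ t=t(z,w)=\sqrt{\frac{\eps_2(w)}{\eps_1(z)}},\qquad r=\frac{\|f(w)\|}{\|f_\tau(z)\|}. \]
As $f$ and $f_\tau$ have no common zero, $0<r<\infty$. The arithmetic-geometric mean inequality gives
\begin{equation}\label{amgm}
\frac{|\nabla_zF_1|\,|\nabla_wF_2|}{\|f'(z)\|\,\|f_\tau'(w)\|}\le\frac{t\,r}2\,\frac{|\nabla_zF_1|^2}{\|f_\tau'(w)\|^2}+\frac1{2\,t\,r}\,\frac{|\nabla_wF_2|^2}{\|f'(z)\|^2}.
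\end{equation}

Consider the contribution of the first term on the right to (\ref{double}). Condition on $f$, which fixes $z$ and $|\nabla_zF_1|$. Apply Proposition \ref{key} with $\varphi(w)=\kappa(z,w)\,t(z,w)$, and then use (\ref{density}). The contribution is at most
\[ \frac1{4\pi}\iint\eps_1(z)\,t(z,w)\,\kappa J(\kappa)\,dA(z)\,dA(w)=\frac12\iint\Gamma(z,w)\sqrt{\eps_1(z)\eps_2(w)}\,dA(z)\,dA(w). \]
Exchanging $(f,z,F_1)$ with $(f_\tau,w,F_2)$ replaces $r$ by $1/r$ and $t$ by $1/t$. Since $(f,f_\tau)$ is exchangeable, the second term in (\ref{amgm}) obeys the same bound. Adding the two bounds proves Theorem \ref{abs}. \qed

\begin{thebibliography}{HKPV}

\bibitem[BL]{BL} S. Bobkov and M. Ledoux, Poincar\'e's inequalities and Talagrand's concentration phenomenon for the exponential distribution, \textsl{Probab. Theory Related Fields} 107 (1997).

\bibitem[Ch]{Ch} D. Chafa\"i, An optimal Poincar\'e inequality for the complex Ginibre log-gas, arXiv:2608.19358.

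\bibitem[DFT]{DFT} G. Dell'Antonio, R. Figari and A. Teta, Hamiltonians for systems of $N$ particles interacting through point interactions, \textsl{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 60 (1994).

\bibitem[GGT]{GGT} U. Gangopadhyay, S. Ghosh and K. A. Tan, Approximate Gibbsian structure in strongly correlated point fields and generalized Gaussian zero ensembles, arXiv:2211.01940.

\bibitem[Gh]{Gh} S. Ghosh, Rigidity and tolerance in Gaussian zeroes and Ginibre eigenvalues: quantitative estimates, arXiv preprint (2012).

\bibitem[GP]{GP} S. Ghosh and Y. Peres, Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues, \textsl{Duke Math. J.} 166 (2017).

\bibitem[HKZ]{HKZ} H. Hedenmalm, B. Korenblum and K. Zhu, \textsl{Theory of Bergman Spaces}, Springer, 2000.

\bibitem[HS]{HS} B. Helffer and J. Sj\"ostrand, On the correlation for Kac-like models in the convex case, \textsl{J. Stat. Phys.} 74 (1994).

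\bibitem[HPS]{HPS} C. Houdr\'e, V. P\'erez-Abreu and D. Surgailis, Interpolation, correlation identities, and inequalities for infinitely divisible variables, \textsl{J. Fourier Anal. Appl.} 4 (1998).

\bibitem[HKPV]{HKPV} J. B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, \textsl{Zeros of Gaussian Analytic Functions and Determinantal Point Processes}, Amer. Math. Soc., 2009.

\bibitem[Me]{Me} G. Menz, A Brascamp--Lieb type covariance estimate, \textsl{Electron. J. Probab.} 19 (2014).

\bibitem[NS11]{NS11} F. Nazarov and M. Sodin, Fluctuations in random complex zeroes: asymptotic normality revisited, \textsl{Int. Math. Res. Not.} (2011).

\bibitem[NS12]{NS12} F. Nazarov and M. Sodin, Correlation functions for random complex zeroes: strong clustering and local universality, \textsl{Comm. Math. Phys.} 310 (2012).

\bibitem[Os96]{Os96} H. Osada, Dirichlet form approach to infinite-dimensional Wiener processes with singular interactions, \textsl{Comm. Math. Phys.} 176 (1996).

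\bibitem[Os10]{Os10} H. Osada, Tagged particle processes and their non-explosion criteria, \textsl{J. Math. Soc. Japan} 62 (2010).

\bibitem[Os13]{Os13} H. Osada, Interacting Brownian motions in infinite dimensions with logarithmic interaction potentials, \textsl{Ann. Probab.} 41 (2013).

\bibitem[SZ]{SZ} B. Shiffman and S. Zelditch, Number variance of random zeros on complex manifolds, \textsl{Geom. Funct. Anal.} 18 (2008).

\bibitem[Su]{Su} K. Suzuki, Spectral gap for unlabelled Ginibre interacting Brownian motion, arXiv:2608.17437.

\end{thebibliography}
\end{document}
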